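\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\renewcommand{\subset}{\subseteq}
\renewcommand{\bar}{\overline}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\nsgp}{\trianglelefteq}

\begin{document}

\title{The optimal exponent for growth in linear groups}
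\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite symmetric subset of $\GL_n(\F)$, over any field, with $|A^3|\le K|A|$. Eberhard, Murphy, Pyber and Szab\'o proved that $A$ is covered by $K^{O_n(1)}$ cosets of a normal subgroup of $\gen A$ which is nilpotent modulo a finite normal subgroup $H\subset A^{O_n(1)}$. We show that $(n^nK)^{O(n^2)}$ cosets suffice, and that at the same time $H\subset A^4$. Both the order $n^2$ of the exponent and the number $4$ are best possible. The proof does not use the Product Theorem. It rests on a non-concentration estimate for hypersurfaces in which the power of $K$ lost is independent of $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Call a subset $A$ of a group \emph{$K$-tripling} if it is finite, nonempty and symmetric and $|A^3|\le K|A|$. Helfgott conjectured that in a linear group every such set is accounted for by a finite group and a nilpotent group, with losses polynomial in $K$. This is now known over all fields.

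\begin{theorem}[Eberhard, Murphy, Pyber, Szab\'o \cite{EMPS}]\label{thm:EMPS}
If $A\subset\GL_n(\F)$ is $K$-tripling, with $n,K\ge2$, then $\gen A$ has normal subgroups $H\le\Gamma$ such that $A$ meets $K^{O_n(1)}$ cosets of $\Gamma$, the quotient $\Gamma/H$ is nilpotent of step at most $n-1$, and $H\subset A^{O_n(1)}$.
\end{theorem}

Neither of the two functions of $n$ is made explicit in \cite{EMPS}. We find the true size of both.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\ge2$, let $\F$ be a field of characteristic $p\ge0$, and let $A\subset\GL_n(\F)$ be $K$-tripling. Then $G=\gen A$ has normal subgroups $H\le\Gamma$ such that
\begin{enumerate}[(1)]
\item $A$ is covered by $(n^nK)^{Cn^2}$ cosets of $\Gamma$,
\item $\Gamma/H$ is nilpotent of step at most $n-1$,
\item $aH\subset A^3$ for some $a\in A$, and in particular $H\subset A^4$.
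\end{enumerate}
If $p=0$ then $H=1$. If $p>0$ then $H$ has a perfect normal subgroup $P$ such that $H/P$ is a $p$-group and $P/O_p(P)$ is a central product of quasisimple groups of Lie type in characteristic $p$.

If all composition factors of the $G$-module $\bar\F^n$ have dimension at most $m$, then the exponent $Cn^2$ in \textup{(1)} may be replaced by $Cmn$.
\end{theorem}

So $K^{O(n^2)}$ cosets suffice once $K\ge n^n$, and $K^{O(n^3\log n)}$ cosets suffice for every $K\ge2$. The next result shows that the exponents cannot be improved.

\begin{theorem}\label{thm:sharp}
Fix $n\ge3$.
\begin{enumerate}[(1)]
\item For arbitrarily large $K$ there is a $K$-tripling set $A$ in some $\GL_n(\F)$ which meets at least $K^{(n^2+n-2)/2-o(1)}$ cosets of every finite-by-nilpotent normal subgroup of $\gen A$. For $3\le m\le n$ the order $mn$ in Theorem~\ref{thm:main} is likewise best possible.
\item In Theorem~\ref{thm:main}\textup{(3)} one can require neither that $H\subset A^3$ nor that $A^2$ contain a coset of $H$, even if $1\in A$, $K=10$, and any bound depending only on $n$ is allowed for the number of cosets.
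\end{enumerate}
\end{theorem}

\begin{remark}
Two questions are not settled here.
\begin{enumerate}[(a)]
\item We do not know whether the factor $n^n$ can be removed, that is, whether $K^{O(n^2)}$ cosets suffice when $2\le K<n^n$. It comes from the Weyl group and from the index in Jordan's theorem.
\item The lower bound uses the normality of $\Gamma$. Without normality the exponent may be much smaller (compare the question in \cite{PS-survey} and the example in \cite[\S3.1]{EMPS}), and we have no better upper bound in that case.
\end{enumerate}
\end{remark}

\subsection{Relation to previous literature}

The subject begins with Helfgott's theorem on $\SL_2(\F_p)$ \cite{H-SL2} and its extension, the Product Theorem of Breuillard, Green and Tao \cite{BGT-linear} and Pyber and Szab\'o \cite{PS}. Theorem~\ref{thm:EMPS} was known in characteristic zero from \cite{BGT-linear}, and over prime fields from the work of Gill and Helfgott \cite{GH} together with that of Pyber and Szab\'o. Bajpai, Dona and Helfgott \cite{BDH1,BDH2} made the dependence on the rank in the Product Theorem explicit for untwisted classical groups.

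For arbitrary groups there is the structure theorem of \cite{BGT}. An effective form of it has recently appeared in \cite{Q}, and quasipolynomial bounds have been announced by Jing and Tran \cite{JT}. In that generality the bounds cannot be polynomial in $K$ and $\Gamma$ cannot be normal \cite[\S3]{EMPS}, so these results do not imply Theorem~\ref{thm:EMPS} or Theorem~\ref{thm:main}.

We use neither Theorem~\ref{thm:EMPS} nor the Product Theorem, but we borrow several ideas from their proofs. Pivoting on maximal tori comes from \cite{H-SL2,BGT-linear,PS}, and pivoting on vectors from \cite{GH}. The reduction to finite fields and the affine conjugating trick come from \cite{EMPS}. So does the practice of resetting word lengths during an induction by means of Gowers's trick \cite{Gowers,BNP}. The choice of a subvariety in Lemma~\ref{lem:select} is in the spirit of the dimension estimates of \cite{LP,BGT-linear,PS}. The main new ingredients are Proposition~\ref{prop:generate}, the relative form of quasirandomness in Lemma~\ref{lem:relative}, and the construction of $\Gamma$ in Section~\ref{sec:part3}. We depend on the classification of finite simple groups through the results quoted in Section~\ref{sec:linear}.

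\subsection{Outline of the paper}

Section~\ref{sec:examples} proves Theorem~\ref{thm:sharp}. Section~\ref{sec:toolbox} collects tools, and Section~\ref{sec:finitization} reduces Theorem~\ref{thm:main} to finite groups.

Our aim throughout is to lose only $K^{O(1)}$ for each of the $n^2$ dimensions of $\GL_n$. In Section~\ref{sec:diffuse} we call a set \emph{diffuse} in a variety if only a small proportion of it lies on any hypersurface section of low degree. Diffuse subsets are easy to find. The key point is that if several subsets of $A^2$ are diffuse in some varieties, then $A^2$ is diffuse in the algebraic group that these varieties generate, with a loss of only $K^{O(1)}$. This replaces escape from subvarieties and the Larsen--Pink inequality.

Section~\ref{sec:part1} shows that it suffices to find suitable normal subgroups of $G/O_p(G)$. Section~\ref{sec:part2} shows that if $A$ is diffuse in an insoluble group then $A^4$ contains a highly quasirandom subgroup. In Section~\ref{sec:part3} we set aside the components of $G/O_p(G)$ that lie in $A^4$. The diffuse subsets of what remains then generate a soluble group. By intersecting $n$ conjugates of this group we reach a torus, and inside the torus we find a normal subgroup with no small roots.

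\section{Notation}

We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}x^y$. The lower central series is $(\gamma_i)$, the largest normal $p$-subgroup is $O_p$, and the \emph{perfect core} of a finite group is the last term of its derived series. A finite group is \emph{$D$-quasirandom} if all its nontrivial irreducible complex representations have degree at least $D$. If $D>1$, such a group is perfect and has no proper subgroup of index at most $D$. Bold letters denote algebraic groups.

For a $K$-tripling set $A$ and subgroups $L\le H$ of the ambient group, put
\[
A_k=(A\cup\{1\})^k,\qquad |H|_A=|A^2\cap H|,\qquad [H:L]_A=|H|_A/|L|_A .
\]

All implied constants are absolute, and $c$ denotes a positive absolute constant which may change from line to line. We write $X\lesssim Y$ for $X\le K^{O(1)}Y$. Replacing $K$ by $n^nK$, \emph{we assume from Section~\ref{sec:toolbox} onwards that $K\ge n^n\ge4$}. Thus $n^{O(n)}\lesssim1$, and the bound to be proved is $K^{O(mn)}$. One may always take $m=n$.

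\section{Examples}\label{sec:examples}

\subsection{The number of cosets}

Let $q\ge n^2$ be a prime power and $\F=\F_q(t)$. Let $B$ be the upper triangular subgroup of $\SL_n(\F_q)$, let $s_1,\dots,s_{n-1}\in\SL_n(\F_q)$ represent the simple reflections, and let $u=1+te_{1n}$. Put
\[
S=\{s_1^{\pm1},\dots,s_{n-1}^{\pm1},u^{\pm1}\},\qquad A=B\cup S .
\]
We have $|Bs_iB|=q|B|$. Also $|BuB|\le q|B|$, since $u$ commutes with every $b\in B$ with $b_{11}=b_{nn}$. As
\[
A^3\subset B\cup BSB\cup S^2B\cup SBS\cup BS^2\cup S^3 ,
\]
the set $A$ is $K$-tripling with $K=15nq$.

Since $n\ge3$, the group $\gen A$ contains all elementary matrices over $\F_q[t]$, so it is Zariski dense in $\SL_n$. Its finite-by-nilpotent normal subgroups are therefore central. The number of cosets of such a subgroup which meet $A$ is at least
\[
|B|/n=(q-1)^{n-1}q^{n(n-1)/2}/n=K^{(n^2+n-2)/2-o(1)}\qquad(q\to\infty).
\]

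Now place $\lfloor n/m\rfloor$ copies of the $m$-dimensional example along the diagonal, taking the product of the groups $B$ and the union of the sets $S$. The same $K$ works, and the exponent is $\lfloor n/m\rfloor(m^2+m-2)/2\ge mn/4$. This proves Theorem~\ref{thm:sharp}(1).

\subsection{The word length}

Let $q$ be large and odd, let $L=\SL_n(\F_q)$, and let $L^-$ be the set of matrices of determinant $-1$. By counting, some $h\in L\setminus\{1\}$ has at most one square root in $L^-$. Let $R\subset L^-$ be maximal among symmetric sets with $h\notin R^2$. For each $x\in L^-\setminus R$, one of $x^{\pm1}$ lies in $hR\cup Rh$ or has square $h$. Hence $|L|\le5|R|+2$, and $A=R\cup\{1\}$ is $10$-tripling.

If $A$ meets boundedly many cosets of $\Gamma$, then $\Gamma\cap L$ has bounded index in $L$, so $\Gamma\ge L$. If also $\Gamma/H$ is nilpotent then $H\ge L$. But $h\notin A^3$, and $A^2$ contains neither $L$ nor $L^-$. This proves Theorem~\ref{thm:sharp}(2).

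\section{Toolbox}\label{sec:toolbox}

\subsection{Basic arithmetic combinatorics}

The following estimates are standard; see \cite[\S\S3--4]{H-survey}.

\begin{lemma}\label{lem:basic}
Let $A$ be $K$-tripling, let $L\le H$ be subgroups, and let $k\ge2$.
\begin{enumerate}[(1)]
\item $|A_k|\le K^k|A|$ and $|A_k\cap H|\le K^{k+1}|H|_A$.
\item $A_k\cap H$ is covered by $K^{k+3}$ sets $z(A^2\cap H)^2$ with $z\in H$.
\item The number $N$ of left cosets of $L$ meeting $A_k\cap H$ satisfies
\[K^{-5}[H:L]_A\le N\le K^{k+3}[H:L]_A.\]
\item $A^2\cap H$ and all homomorphic images of $A$ are $K^{O(1)}$-tripling.
\end{enumerate}
\end{lemma}

\begin{proof}
Ruzsa's triangle inequality gives $|A^k|\le K^{k-2}|A|$ for $k\ge3$. Moreover $|AH/H|\,|A_k\cap H|\le|A_{k+1}|$ and $|A|\le|AH/H|\,|H|_A$. This gives (1), and (2) follows by Ruzsa's covering lemma. For (3) use $N|L|_A\le|A_{k+2}\cap H|$ and $|H|_A\le N|A_4\cap L|$. Part (4) follows from (1) and (3).
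\end{proof}

We use some consequences without comment. For $a\in A$ we have $|H^a|_A\lesssim|H|_A$. For any subgroup $M$ we have
\[
[H\cap M:L\cap M]_A\lesssim[H:L]_A\lesssim[H:L].
\]
Factoring out a normal subgroup contained in $L$ changes $[H:L]_A$ by a factor of at most $K^{O(1)}$.

\subsection{Quasirandomness}

In this subsection $A$ is a $K$-tripling subset of a finite group $G$.

\begin{lemma}[Gowers's trick]\label{lem:gowers}
Let $H\le G$ be $D$-quasirandom.
\begin{enumerate}[(1)]
\item If $B_1,B_2,B_3\subset H$ have size greater than $D^{-1/3}|H|$, then $B_1B_2B_3=H$.
\item If $|H|_A\ge K^{-k}|H|$ and $D>K^{3k+3}$, then $H\subset A^4$. The first hypothesis holds if $H\subset A_{k-1}$ and $k\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Corollary~2.6]{BNP}. For (2), note that $|AH/H|\le|A^3|/|H|_A$. So for some $a\in A$ the set $B=a^{-1}A\cap H$ has size at least $K^{-k-1}|H|$. Then $aH=aBB^{-1}B\subset A^3$.
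\end{proof}

Let $\rho$ be the left regular representation on $\ell^2(G)$. For $H\le G$ let $u_H$ be the uniform probability measure on $H$. For a function $\kappa$ on $G$ let $\|\kappa\|_H$ be the norm of the map $\phi\mapsto\kappa*\phi$ restricted to $\{\phi:u_H*\phi=0\}$.

\begin{lemma}\label{lem:density}
Let $H\le G$ and let $\kappa$ be a probability measure with $\kappa(A_k)\ge K^{-k}$ and $\|\kappa\|_H\le K^{-2k-2}$. Then $|H|_A\ge K^{-O(k)}|H|$.
\end{lemma}

\begin{proof}
We have $\langle\kappa*1_A,1_{A_{k+1}}\rangle\ge K^{-k}|A|$, so $\|\kappa*1_A\|_2\ge K^{-(3k+1)/2}|A|^{1/2}$. On the other hand
\[
\|\kappa*1_A\|_2\le\|\kappa\|_H|A|^{1/2}+\|u_H*1_A\|_2,\qquad \|u_H*1_A\|_2^2\le|A|\,|H|_A/|H| .\qedhere
\]
\end{proof}

The subgroup $H$ of Theorem~\ref{thm:main} need not be quasirandom; it may be abelian. However, its characters of small degree are moved a great deal by $A$, and this is enough. If $H\le\Gamma$ are normal in $G$, we call $H$ \emph{$D$-quasirandom relative to $\Gamma$} if
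\[
\sigma(1)\,[\Gamma:I_\Gamma(\sigma)]_A\ge D
\]
for every nontrivial irreducible character $\sigma$ of $H$. Here $I_\Gamma(\sigma)$ is the stabilizer of $\sigma$ in $\Gamma$.

\begin{lemma}\label{lem:relative}
For every $k$ there is $C$ such that the following holds whenever $H$ is $D$-quasirandom relative to $\Gamma$ and $D\ge K^C$.
\begin{enumerate}[(1)]
\item If $|H|_A\ge K^{-k}|H|$, then $aH\subset A^3$ for some $a\in A$.
\item If $H\subset A^4Z(\Gamma)$, then $|H|_A\gtrsim|H|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v,w$ be unit vectors killed by $u_H$, and let $v_\sigma,w_\sigma$ be their $H$-isotypic components.

(1) Let $R\subset A$ represent the cosets of $H$ which meet $A$. By Cauchy--Schwarz and Schur orthogonality,
\[
\Big|\sum_{a\in A}\langle\rho(a)v,w\rangle\Big|^2
\le|A|\sum_{a\in R}\sum_{h\in H}|\langle\rho(ah)v,w\rangle|^2
\le|A||H|\sum_\sigma\frac{\|v_\sigma\|^2}{\sigma(1)}\sum_{a\in R}\|w_{{}^a\sigma}\|^2,
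\]
where ${}^a\sigma(h)=\sigma(h^a)$. The number of $a\in R$ giving any one character ${}^a\sigma$ is at most the number of cosets of $H$ meeting $A^2\cap I_G(\sigma)$, which is
\[
\lesssim[I_G(\sigma):H]_A\lesssim\frac{|A|}{[\Gamma:I_\Gamma(\sigma)]_A\,|H|_A}.
\]
Hence $f=1_A$ satisfies $\|f\|_H^2\lesssim K^k|A|^2/D$.

Write $f=f_0+f_1$ with $f_0=u_H*f$. Since $u_H$ is a central idempotent, $f^{*3}=f_0^{*3}+f_1^{*3}$, and $\|f_1^{*3}\|_\infty\le\|f\|_H|A|$. Also
\[
\sum_{a\in A}f_0^{*3}(a)=\|f_0*f_0\|_2^2\ge|A|^4/|A^2H|\gtrsim K^{-k}|A|^3 .
\]
So $f_0^{*3}(a)\gtrsim K^{-k}|A|^2$ for some $a\in A$. As $f_0^{*3}$ is constant on $aH$, the function $f^{*3}$ is positive on $aH$ if $C$ is large.

(2) Choose $b\in A^2\cap\Gamma$ and $h,h'\in H$ uniformly and independently. Put $x=bh'$ and let $\kappa$ be the law of $[x,h]$. Central factors do not affect commutators, so $\kappa$ is supported on $A_{20}$. With $\Pi_x=\Ex_h\rho(x^h)$ we have $\|\kappa*v\|_2\le\Ex_x\|\Pi_xv\|_2$.

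The operator $\Pi_x$ commutes with $H$, and it maps the $\sigma$-component into the ${}^b\sigma$-component. So it vanishes on the $\sigma$-component unless $b\in I_\Gamma(\sigma)$. In that case write the component as $\mathbb C^{\sigma(1)}\otimes\mathcal M$, with $h$ acting as $\rho_\sigma(h)\otimes1$. By Schur's lemma $b$ acts as $\beta\otimes\tau$ with $\beta,\tau$ unitary, and $\Pi_x$ acts as $\sigma(1)^{-1}\tr(\beta\rho_\sigma(h'))\,1\otimes\tau$. Since $\Ex_{h'}|\tr(\beta\rho_\sigma(h'))|^2=1$,
\[
\Ex_x\|\Pi_xv\|_2^2=\sum_\sigma\frac{\|v_\sigma\|^2}{\sigma(1)^2[\Gamma:I_\Gamma(\sigma)]_A}\le\frac1D .
\]
Now apply Lemma~\ref{lem:density}.
\end{proof}

\subsection{Finite linear groups}\label{sec:linear}

We need the modular form of Jordan's theorem with a good bound. Collins gives $(n+2)!$ for $n\ge71$.

\begin{theorem}[Weisfeiler \cite{W}, Collins \cite{Collins}]\label{thm:jordan}
A finite completely reducible group $G\le\GL_n(\bar\F_p)$ has a normal subgroup $G_0=ZE_1\cdots E_r$ of index $n^{O(n)}$, where $Z$ is central in $G_0$ and the $E_i$ are pairwise commuting quasisimple groups of Lie type in characteristic $p$, permuted by $G$.
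\end{theorem}

\begin{lemma}\label{lem:lie}
In Theorem~\ref{thm:jordan}, let $\F_{q_i}$ be the field of definition of $E_i$.
\begin{enumerate}[(1)]
\item $E_i$ is $cq_i^c$-quasirandom.
\item If $y\in G_0$ does not centralize $E_i$, and $\chi$ is an irreducible character of $G_0$ which is nontrivial on $E_i$, then $|\chi(y)|=O(q_i^{-c}\chi(1))$.
\item In a suitable basis, the entries of the elements of $E_i$ take $O(q_i^3)$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is due to Landazuri and Seitz \cite{LS}. For $G_0=E_i$, part (2) is Gluck's bound \cite{Gluck}. The general case follows because irreducible representations of a central product are tensor products. For (3), $E_i$ is completely reducible by Clifford's theorem. With finitely many exceptions, which the implied constant absorbs, $E_i$ is a quotient of the simply connected group of its type, and this group has a splitting field of order at most $q_i^3$ \cite[Theorem~5.1.4 and Proposition~5.4.4]{KL}.
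\end{proof}

\begin{lemma}[{\cite[\S4.2]{EMPS}, after \cite{NP}}]\label{lem:perfect}
A finite perfect group whose quotient by its soluble radical is $D$-quasirandom is itself $cD^{1/2}$-quasirandom.
\end{lemma}

\section{Finitization}\label{sec:finitization}

We follow the idea of \cite[\S5]{EMPS}, keeping track of the word lengths.

\begin{proposition}\label{prop:finite}
It suffices to prove Theorem~\ref{thm:main} for the fields $\bar\F_p$.
\end{proposition}

\begin{proof}
Extending the field and conjugating, we may assume that $A$ is block triangular with diagonal blocks of size at most $m$. The entries of $A$ generate a finitely generated domain. Its maximal ideals have finite index and zero intersection. So for each $j\ge8$ there is a maximal ideal such that the reduction map $\pi_j$ is injective on $A_j$. If $p=0$ we may also require that the ideal does not contain $|A^4|!$.

The set $\pi_j(A)$ is $K$-tripling. Let $\Gamma_j$, $H_j$ and $\pi_j(a_j)$ be given by the theorem for this set. Pass to an infinite set of $j$ on which
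\[
a=a_j,\qquad H=A^4\cap\pi_j^{-1}(H_j),\qquad A^2\cap\pi_j^{-1}(\Gamma_j)
\]
are all constant. Injectivity on $A_8$ shows that $H$ is a normal subgroup of $G$, that $H\cong H_j$, and that $aH\subset A^3$.

Let $\Gamma=\bigcap_j\pi_j^{-1}(\Gamma_j)\nsgp G$. Then $H\le\Gamma$, and two elements of $A$ are congruent modulo $\Gamma$ exactly when their images are congruent modulo $\Gamma_j$. If $x\in\gamma_n(\Gamma)$ then $\pi_j(x)\in\pi_j(H)$ for all $j$, so $x\in H$. Finally, a nontrivial $H_j$ has order divisible by the residue characteristic. If $p=0$ this characteristic exceeds $|A^4|$, so $H=1$.
\end{proof}

From now on $\F=\bar\F_p$, so every finite subset of $\GL_n(\F)$ generates a finite group.

\section{Diffuse measures}\label{sec:diffuse}

Embed $\GL_n$ in affine $2n^2$-space by $x\mapsto(x,x^{-1})$. Degrees of polynomials and of varieties refer to this embedding. Translations and inversion are induced by linear automorphisms of the ambient space, so they preserve degrees. A \emph{variety} is an irreducible closed subset of $\GL_n(\F)$.

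\begin{definition}
A finitely supported probability measure $\nu$ on a variety $X$ is \emph{$\eps$-diffuse in $X$} if $\nu(\{f=0\})\le d\eps$ for every $d\ge1$ and every polynomial $f$ of degree at most $d$ which is not identically zero on $X$. A finite set is $\eps$-diffuse if its uniform measure is.
\end{definition}

A subset of density $\beta$ in an $\eps$-diffuse set is $\eps/\beta$-diffuse. If $d\eps<1$, a polynomial of degree $d$ which vanishes on the support of $\nu$ vanishes on $X$. A polynomial of degree $d$ which is not constant on $X$ takes at least $1/(d\eps)$ values on the support.

\begin{lemma}\label{lem:select}
For $0<\eps<1$, a finite set $B$ and a variety $X$, put
\[
\Phi_\eps(B,X)=|B\cap X|\,\eps^{\dim X}/\deg X .
\]
If $B\cap X\ne\emptyset$, there is a variety $Y\subset X$ such that $\Phi_\eps(B,Y)\ge\Phi_\eps(B,X)$ and $B\cap Y$ is $\eps$-diffuse in $Y$.
\end{lemma}

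\begin{proof}
Only finitely many values of $\Phi_\eps(B,\cdot)$ exceed a given positive number, so we can choose $Y\subset X$ to maximize it. Let $f$ have degree at most $d$ and be nonzero on $Y$. The components $Y_i$ of $Y\cap\{f=0\}$ have dimension $\dim Y-1$, and $\sum\deg Y_i\le d\deg Y$ by B\'ezout's theorem. By maximality $|B\cap Y_i|\le\eps|B\cap Y|\deg Y_i/\deg Y$. Sum over $i$.
\end{proof}

\begin{proposition}\label{prop:generate}
Let $A\subset\GL_n(\F)$ be $K$-tripling. Consider a nonempty family of varieties $X$, each carrying an $\eps$-diffuse measure supported on $A^2$, and let $\bH$ be the group generated by all the sets $X^{-1}X$. Then $\bH$ is closed and connected, and $A^2\cap\bH$ is $K^{O(1)}\eps$-diffuse in $\bH$.
\end{proposition}

\begin{proof}
The first assertion is standard \cite[\S7.5]{Hum}, and it applies to each subfamily. By dimension, $\bH$ is generated by $S=S_1\cup\dots\cup S_r$, where $S_j=X_j^{-1}X_j$ and $r\le n^2$.

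Let $s_j=u^{-1}v$, where $u,v$ are independent samples from the measure on $X_j$. Then $s_j\in A_4$, and $s_j^{-1}$ has the same law as $s_j$. If $f$ has degree at most $d$ and is not identically zero on $S_j$, then
\begin{equation}\label{eq:step}
\Pr(f(s_j)=0)\le2d\eps .
\end{equation}
Indeed, choose $v_0\in X_j$ such that $f(u^{-1}v_0)$ is not identically zero in $u\in X_j$. With probability at least $1-d\eps$ this value is nonzero, and then $f(u^{-1}v)$ is not identically zero in $v\in X_j$.

Now fix $f$ of degree at most $d$, not identically zero on $\bH$. We may assume $d\eps\le1/4$. Define the \emph{depth} $\delta(x)$ of $x\in\bH$ to be the least $i\ge0$ such that $f$ is not identically zero on $xS^i$. It is finite, and it is positive exactly when $f(x)=0$. Clearly $\delta(xs)\ge\delta(x)-1$ for $s\in S$. We make two observations, for $i\ge1$.
\begin{enumerate}[(a)]
\item If $\delta(x)=i$, then $\Pr(\delta(xs_j)=i-1)\ge1/2$ for some $j$. Indeed there are $j$ and $z\in S^{i-1}$ such that $s\mapsto f(xsz)$ is not identically zero on $S_j$, and \eqref{eq:step} applies.
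\item If $\delta(y)=i-1$, then $\Pr(\delta(ys_j^{-1})=i)\le2d\eps$ for every $j$. Indeed $f(yz)\ne0$ for some $z\in S^{i-1}$, so $s\mapsto f(ysz)$ is nonzero at $1\in S_j$, and \eqref{eq:step} applies.
\end{enumerate}

Give $x\in\gen A\cap\bH$ the weight $w(x)=K^{-2|x|}$, where $|x|$ is the word length with respect to $A$. Then $w(x)\le K^8w(xs_j)$. Let $w_i$ be the total weight of the elements of depth $i$. By (a), the substitution $y=xs_j$, and (b),
\begin{align*}
\tfrac12w_i&\le\sum_j\sum_{\delta(x)=i}w(x)\Pr(\delta(xs_j)=i-1)\\
&\le K^8\sum_j\sum_{\delta(y)=i-1}w(y)\Pr(\delta(ys_j^{-1})=i)\le2K^8n^2d\eps\,w_{i-1}.
\end{align*}
By Lemma~\ref{lem:basic}(1) the total weight is at most $\sum_{k\ge0}K^{-2k}K^{k+1}|\bH|_A\le2K|\bH|_A$. Summing over $i\ge1$ therefore gives
\[
K^{-4}|A^2\cap\bH\cap\{f=0\}|\le\sum_{i\ge1}w_i\le8K^9n^2d\eps\,|\bH|_A .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:powers}
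Let $A$ be a $K$-tripling subset of a closed connected group $\bH$. If some measure $\nu$ on $A$ is $\eps$-diffuse in $\bH$, then $A_k$ is $K^{k+1}\eps$-diffuse in $\bH$ for every $k\ge1$.
\end{lemma}

\begin{proof}
For $Y=\{f=0\}$ we have $|A_k\cap Y|\le\sum_{x\in A_{k+1}}\nu(x^{-1}Y)\le d\eps|A_{k+1}|$.
\end{proof}

\begin{lemma}\label{lem:field}
In Theorem~\ref{thm:jordan}, suppose that some subset of $G_0$ is $\eps$-diffuse in a closed connected group $\bH$ which does not centralize $E_i$. Then $q_i\ge c\eps^{-1/3}$.
\end{lemma}

\begin{proof}
Choose $e\in E_i$ not centralized by $\bH$. In the basis of Lemma~\ref{lem:lie}(3), some entry of $x^{-1}ex$ is a polynomial of degree $2$ in $x$ which is not constant on $\bH$. It takes $O(q_i^3)$ values on $G_0$.
\end{proof}

\section{Main proof part 1: lifting through the \texorpdfstring{$p$}{p}-core}\label{sec:part1}

Let $A\subset\GL_n(\F)$ be $K$-tripling and let $G=\gen A$. Fix a composition series of the $G$-module $\F^n$, and write $\bar x$ for the map induced by $x$ on the direct sum of its factors. The kernel of $G\to\bar G$ is $U=O_p(G)$, and $\gamma_n(U)=1$.

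An abelian normal subgroup $T$ of $\bar G$ has order prime to $p$, so it is diagonalizable. A \emph{root} of $T$ is a nontrivial quotient of two of its diagonal characters. There are fewer than $n^2$ roots.

\begin{proposition}\label{prop:lift}
There is an absolute constant $C_1$ such that the following holds for $D\ge K^{C_1}$. Let $T$ and $E$ be commuting normal subgroups of $\bar G$ such that
\begin{enumerate}[(i)]
\item $E$ is $D$-quasirandom and $E\subset\bar A^4$,
\item $T$ is abelian and $[T:\ker\alpha]_{\bar A}\ge D$ for every root $\alpha$ of $T$.
\end{enumerate}
Let $\Gamma\nsgp G$ be the preimage of $TE$, let $H=\gamma_n(\Gamma)$, and let $P$ be the perfect core of $\Gamma$. Then $aH\subset A^3$ for some $a\in A$. Moreover $H/P$ is a $p$-group and $P/O_p(P)\cong E$.
\end{proposition}

The proof occupies the rest of this section. Let $\Delta\nsgp G$ be the preimage of $T$. By the Schur--Zassenhaus theorem $\Delta=U\rtimes\tilde T$ with $\tilde T\cong T$. Since $\bar P=E$ we have $\Gamma=PU\tilde T$.

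By coprime action \cite[\S24]{Asch}, the group $R=[U,\tilde T]$ satisfies $R=[R,\tilde T]$ and $U=R\,C_U(\tilde T)$, and $R/R'$ has no trivial $\tilde T$-composition factor. The quotient $\Gamma/PR$ is generated by commuting images of $U$ and $\tilde T$, so it is nilpotent of step at most $n-1$. Therefore $H=PR$. This proves the last sentence of the proposition.

The group $U$ lies in a block unitriangular group. That group has a filtration whose factors are sums of spaces of homomorphisms between composition factors of $\F^n$. Consequently
\begin{equation}\label{eq:factors}
\parbox{0.82\textwidth}{each nontrivial $\tilde T$-composition factor of $U$ is a field $\F_p(\alpha(T))$, on which $T$ acts by multiplication through a root $\alpha$.}
\end{equation}

\subsection{Relative quasirandomness}

\begin{lemma}\label{lem:RQ}
The group $H$ is $K^{-O(1)}D^{1/2}$-quasirandom relative to $\Gamma$.
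\end{lemma}

\begin{proof}
Let $\sigma$ be a nontrivial irreducible character of $H$. Put $I=I_\Gamma(\sigma)$ and $J=[\Gamma:I]_A\ge1$. If $P\not\le\ker\sigma$, then $\sigma(1)\ge cD^{1/2}$ by Lemma~\ref{lem:perfect}. So assume that $Q=H/\ker\sigma$ is a quotient of $R$.

Let $T_1\le T$ be the image of $I\cap\Delta$. After replacing $\tilde T$ by a conjugate, we may assume that the corresponding subgroup $\tilde T_1\le\tilde T$ lies in $I$. We have $[T:T_1]_{\bar A}\lesssim J$. Hence for each root $\alpha$,
\[
D\le[T:T_1]_{\bar A}\,[T_1:T_1\cap\ker\alpha]_{\bar A}\lesssim J\,|\alpha(T_1)| .
\]
If some root is trivial on $T_1$, then $J\gtrsim D$ and we are done. Otherwise, by \eqref{eq:factors}, every $\tilde T_1$-composition factor of $Q/Q'$ is nontrivial and has order $\gtrsim D/J$.

The centre $Z$ of $Q$ is cyclic. It is centralized by $\tilde T_1$, because $\tilde T_1$ fixes the faithful character $\sigma$. So $Q$ is not abelian. Let $Z_2>Z$ be its second centre. The commutator map embeds $Z_2/Z$ equivariantly in $\operatorname{Hom}(Q/Q',Z)$, and hence in the dual of $Q/Q'$. Thus $|Z_2/Z|\gtrsim D/J$.

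Each $x\in Z_2\setminus Z$ is conjugate to $xz$ for some $1\ne z\in Z$, so $\sigma(x)=0$. Therefore $1\le\Ex_{x\in Z_2}|\sigma(x)|^2=\sigma(1)^2/|Z_2/Z|$. It follows that $\sigma(1)^2J\gtrsim D$.
\end{proof}

\subsection{The induction}

We show by downward induction that $H\subset A^4N$ for every $N\nsgp G$ with $N\le U$. The case $N=1$, together with Lemma~\ref{lem:relative}(1), then proves the proposition. The case $N=U$ is hypothesis (i).

Let $N<U$. Pass to $G/N$ and keep the same notation. This changes the tripling constant and the bound in Lemma~\ref{lem:RQ} by powers $K^{O(1)}$. These losses do not accumulate, since each quotient is compared directly with the original group. We now know that
\begin{equation}\label{eq:IH}
H\subset A^4V\quad\text{whenever }1\ne V\le U\text{ and }V\nsgp G .
\end{equation}
By Lemma~\ref{lem:relative}(1) it suffices to prove that $|H|_A\gtrsim|H|$.

If $Z(\Gamma)\cap U\ne1$, this follows from \eqref{eq:IH} and Lemma~\ref{lem:relative}(2). So assume $Z(\Gamma)\cap U=1$, and let $V\le U$ be a minimal normal subgroup of $G$. Then $V$ is elementary abelian and central in $U$, and $V=[V,\Gamma]\le H$.

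Suppose first that $A_{12}\cap V=1$. By \eqref{eq:IH} the set $H_1=A^4\cap H$ meets every coset of $V$ in $H$. If $x,y\in H_1$, then $xy\in zV$ for some $z\in H_1$, and $z^{-1}xy\in A_{12}\cap V=1$. So $H_1$ is a subgroup. In the same way it is normalized by $A$. Thus $H=H_1\times V$ with $H_1\nsgp G$. If $H_1\cap U\ne1$, then \eqref{eq:IH} gives $H\subset A^8$ and we are done.

We claim that $H_1\cap U=1$ is impossible. In that case $H_1$ centralizes $U$ and $R\le H\cap U=V$, so $U=V\,C_U(\tilde T)$. The centre of $C_U(\tilde T)$ is then centralized by $H_1U\tilde T=\Gamma$. Hence $C_U(\tilde T)=1$ and $U=V$. By (ii) some $t\in A^2\cap\Delta$ has image outside every root kernel. By \eqref{eq:factors} the group $L=C_\Delta(t)$ meets $V$ trivially, so it is abelian. For $a\in A$ we have $[t,t^a]\in A_{12}\cap V=1$. So $t^a\in L$, and $L\le C_\Delta(t^a)=L^a$. Thus $L\nsgp G$ and $[L,V]\le L\cap V=1$. This is absurd, as $t\in L$.

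We may therefore assume that $A_{12}\cap V\ne1$. By \eqref{eq:IH} we have $[H:V]_A\gtrsim[H:V]$, so it remains to prove that $|V|_A\gtrsim|V|$. Write $V$ additively, as an irreducible $\bar G$-module, and put $W_k=A_k\cap V$. Then $W_k+W_l\subset W_{k+l}$, and $W_k^g\subset W_{k+2l}$ for $g\in\bar A_l$. There are two cases.

\subsection{The case where \texorpdfstring{$T$}{T} acts nontrivially}

Here $C_V(T)=0$, as $T\nsgp\bar G$. Call $t\in T$ \emph{regular} if $t-1$ is invertible on $V$. Let $S=\bar A^2\cap T$. By \eqref{eq:factors} an element that is not regular lies in a root kernel. So by (ii), $S$ contains a regular element, and the proportion of pairs $(s,s')\in S\times S$ with $s's^{-1}$ not regular is $\lesssim1/D$.

Call $\xi\in V$ \emph{tame} if $\xi(t-1)(t'-1)\in W_{60}$ for some regular $t,t'\in T\cap\bar A_6$. For such $\xi$ the injective map $(t-1)(t'-1)$ sends $W_2+\xi^S$ into $W_{O(1)}$, so $|W_2+\xi^S|\lesssim|W_2|$. By Cauchy--Schwarz the equation $w+\xi^s=w'+\xi^{s'}$ has $\gtrsim|W_2||S|^2$ solutions with $w,w'\in W_2$ and $s,s'\in S$. As $D$ is large, we conclude that
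\begin{equation}\label{eq:tame}
\xi^{s'}-\xi^s\in W_4\text{ and }s's^{-1}\text{ is regular, for }\gtrsim|S|^2\text{ pairs }(s,s').
\end{equation}
In particular $\xi(t-1)\in W_8$ for some regular $t\in T\cap\bar A_4$.

This improvement makes tameness stable. Suppose that also $\xi'(t'-1)\in W_8$, with $t'\in T\cap\bar A_4$ regular, and let $a\in\bar A$. Then
\[
(\xi+\xi')(t-1)(t'-1)\in W_{48},\qquad \xi^a(t^a-1)^2\in W_{26}.
\]
So the tame vectors form a $\bar G$-submodule. It contains $W_{12}\ne0$, as we see by taking $t=t'\in S$ regular. Hence every vector is tame.

Averaging \eqref{eq:tame} over $\xi$, we find one pair $(s,s')$ such that the injective map $\xi\mapsto\xi^{s'}-\xi^s$ sends $\gtrsim|V|$ vectors into $W_4$. Thus $|V|_A\gtrsim|V|$.

\subsection{The case where \texorpdfstring{$T$}{T} acts trivially}

Here $V=[V,E]$, and we use a form of the affine conjugating trick of \cite{EMPS}. Suppose that $\xi^E-\xi\subset W_{144}$. By Lemma~\ref{lem:basic}(2) there is $B\subset E$ with $|B|\gtrsim|E|$ and $\xi^{b'}-\xi^b\in W_8$ for all $b,b'\in B$. Since $E\subset\bar A^4$, it follows that $\xi^e-\xi\in W_{16}$ for $e\in BB^{-1}$. By Lemma~\ref{lem:gowers}(1) we have $E=(BB^{-1})^3$, and
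\[
\xi^{e_1e_2e_3}-\xi=(\xi^{e_1}-\xi)^{e_2e_3}+(\xi^{e_2}-\xi)^{e_3}+(\xi^{e_3}-\xi).
\]
Therefore $\xi^E-\xi\subset W_{72}$.

It follows that $\{\xi:\xi^E-\xi\subset W_{72}\}$ is closed under addition and under the action of $\bar A$. It contains $W_{12}$, so it is all of $V$.

Let $\kappa$ be the law of $\xi^e-\xi$ for uniform $\xi\in V$ and $e\in E$. It is supported on $A_{72}$. Its Fourier coefficient at a character $\psi\ne1$ of $V$ is the probability that $e$ fixes $\psi$. This is at most $1/D$, because $V=[V,E]$ and so the stabilizer of $\psi$ is a proper subgroup of $E$. Lemma~\ref{lem:density} gives $|V|_A\gtrsim|V|$. This completes the proof of Proposition~\ref{prop:lift}.

\section{Main proof part 2: from diffuse to quasirandom}\label{sec:part2}

\begin{proposition}\label{prop:pivot}
There is an absolute constant $C$ such that the following holds for $\eps\le K^{-C}$. Let $\bH\le\GL_n(\F)$ be closed, connected and insoluble. Let $A\subset\bH$ be $K$-tripling and $\eps$-diffuse in $\bH$. Then $A^4$ contains a nontrivial $\eps^{-c}$-quasirandom subgroup.
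\end{proposition}

\subsection{Reductions}

Let $G=\gen A$. By diffuseness every $G$-invariant subspace is $\bH$-invariant. So the map $x\mapsto\bar x$ of Section~\ref{sec:part1} extends to $\bH$, with unipotent kernel. The image $\bar\bH$ is connected, reductive and nonabelian, and the image of the uniform measure on $A$ is $\eps$-diffuse in it.

By Proposition~\ref{prop:lift} with $T=1$ and Lemma~\ref{lem:perfect}, it suffices to find a nontrivial $\eps^{-c}$-quasirandom normal subgroup of $\bar G$ inside $\bar A^4$. We drop the bars. Thus $G$ is completely reducible and $\bH$ is reductive. By Lemma~\ref{lem:powers}, $A_8$ is $K^{O(1)}\eps$-diffuse in $\bH$, and so is any subset of $A_8$ of density $\gtrsim1$.

Let $G_0=ZE_1\cdots E_r$ be as in Theorem~\ref{thm:jordan}, and put $E=E_1\cdots E_r$. The set $A^2\cap G_0$ is $K^{O(1)}\eps$-diffuse. If its elements commuted with one another then, commutation being a linear condition in each variable, $\bH$ would be abelian. So $E\ne1$. By Lemma~\ref{lem:field} we have $q_i\gtrsim\eps^{-1/3}$ for all $i$, so $E$ is $\eps^{-c}$-quasirandom. By Lemma~\ref{lem:gowers}(2) it remains to prove that $|E|_A\gtrsim|E|$.

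\subsection{Pivoting}

Let $\bT$ be a maximal torus of $\bH$. Let $\chi_1,\dots,\chi_l$ be its distinct weights on $\F^n$, with multiplicities $d_1,\dots,d_l$. Call $x\in\bH$ \emph{generic} if it has $l$ distinct eigenvalues.

The semisimple part of a generic element $x$ lies in a maximal torus and has the same centralizer in $\GL_n$ as that torus. Maximal tori of $\bH$ are self-centralizing. So $x$ lies in a unique maximal torus, namely $C_\bH(x)$. Note also that $[N_\bH(\bT):\bT]\le n!$, since this quotient permutes the weights faithfully.

For $\lambda\in\F^\times$ and $x\in\bH$, with semisimple part conjugate to $t\in\bT$, define
\[
f_\lambda(x)=\prod_{i\ne j}\big(\lambda-\chi_i(t)/\chi_j(t)\big)^{d_id_j}.
\]
This is the value at $z=\lambda$ of the characteristic polynomial of conjugation by $x$ on $n\times n$ matrices, after division by $(z-1)^{\sum d_i^2}$. So $f_\lambda$ is a class function given by a polynomial of degree at most $2n^2$. It is not identically zero on the connected group $\bT$. Hence
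\begin{equation}\label{eq:sparse}
|A_8\cap\{f_\lambda=0\}|\lesssim\eps|A| .
\end{equation}
The generic elements are those with $f_1\ne0$. Call a maximal torus \emph{involved} if it contains a generic element of $A^2$. By \eqref{eq:sparse} there is an involved torus.

\begin{lemma}\label{lem:involved}
If $\bT$ is involved and $\alpha=\chi_i/\chi_j$ with $i\ne j$, then $|\ker\alpha|_A\lesssim\eps|\bT|_A$.
\end{lemma}

\begin{proof}
For a partition $\Pi$ of $\{1,\dots,l\}$, let $\bT_\Pi\le\bT$ be the subgroup on which any two weights indexed by the same part agree. Consider partitions in which $i$ and $j$ share a part, and sets $B=A^2\cap x\bT_\Pi$ with $x\in\bT$. Choose $\Pi$ and $B$ to maximize $|B|(2n^2)^{-|\Pi|}$. Then $|B|\ge(2n^2)^{-n}|\ker\alpha|_A$.

If $i'$ and $j'$ lie in different parts, then $\chi_{i'}/\chi_{j'}$ takes each value at most $|B|/2n^2$ times on $B$. Otherwise we could merge these two parts. If they lie in the same part, then $\chi_{i'}/\chi_{j'}$ is constant on $B$.

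Fix $b_0\in B$ and a generic $g\in A^2\cap\bT$. By the last paragraph, at least half of the elements of $gb_0^{-1}B\subset A_6\cap\bT$ are generic. All of them are zeros of $f_\lambda$, where $\lambda=\alpha(g)$. The number of distinct tori $\bT^a$ with $a\in A$ is at least $|A|/|N_\bH(\bT)|_A\gtrsim|A|/|\bT|_A$, and distinct tori share no generic element. Conjugating by $A$ therefore gives
\[
|A_8\cap\{f_\lambda=0\}|\gtrsim|A|\,|\ker\alpha|_A/|\bT|_A .
\]
Compare this with \eqref{eq:sparse}.
\end{proof}

Let $\mathcal T$ be the set of involved tori. For $\bT\in\mathcal T$, the lemma shows that the proportion of non-generic elements in $A^2\cap\bT$ is $\lesssim\eps$. Conjugation by $a\in A$ changes $|\cdot|_A$ by a factor $K^{O(1)}$, so the same holds for $A^2\cap\bT^a$. Thus $\bT^a$ is involved, and $\mathcal T$ is invariant under $G$.

Choose $\bT\in\mathcal T$ with $|\bT|_A$ minimal. Counting generic elements gives $|\mathcal T|\,|\bT|_A\le2|A^2|$. Since $|\bT\cap G_0|_A\gtrsim|\bT|_A$, there is a generic $t\in A^2\cap\bT\cap G_0$. Each torus contains at most $n!$ conjugates of $t$, so
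\[
|t^G|\le n!\,|\mathcal T|\lesssim|A|/|\bT|_A\le|t^A| .
\]
Hence the uniform measure $\kappa$ on $t^G$ satisfies $\kappa(A_4)\gtrsim1$.

The measure $\kappa$ is an average of uniform measures on conjugacy classes $y^{G_0}$. Each such $y$ has abelian centralizer, so it centralizes no $E_i$. On an irreducible representation of $G_0$ with character $\chi$, the uniform measure on $y^{G_0}$ acts as the scalar $\chi(y)/\chi(1)$. Thus $\|\kappa\|_E\lesssim\eps^c$ by Lemma~\ref{lem:lie}(2). Lemma~\ref{lem:density} now gives $|E|_A\gtrsim|E|$, which proves Proposition~\ref{prop:pivot}.

\section{Main proof part 3: the normal subgroup}\label{sec:part3}

\begin{proposition}\label{prop:normal}
Let $A\subset\GL_n(\F)$ be $K$-tripling. Suppose that $\F^n=\bigoplus V_j$, where the $V_j$ are irreducible modules for $G=\gen A$ of dimension at most $m$. Let $D=K^{C_1}$, where $C_1$ is as in Proposition~\ref{prop:lift} and $C_1>30$.

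Then $G$ has commuting normal subgroups $T$ and $E$ which satisfy \textup{(i)} and \textup{(ii)} of Proposition~\ref{prop:lift}, such that $[G:TE]_A\le K^{O(mn)}$ and $E$ is a central product of quasisimple groups of Lie type in characteristic $p$.
\end{proposition}

\subsection{Removing the full components}

Let $G_0=ZE_1\cdots E_r$ be as in Theorem~\ref{thm:jordan}. Call $E_i$ \emph{full} if it is $D$-quasirandom and contained in $A^4$. Let $E$ be the product of the full components.

By Lemma~\ref{lem:gowers}(2), a $D$-quasirandom subgroup contained in $A_8$ is contained in $A^4$. So conjugation by $A$ preserves fullness, and $E\nsgp G$. Multiplying in the full components one at a time also gives $E\subset A^4$. This is (i).

Let $M=C_{G_0}(E)$, so that $M\nsgp G$ and $G_0=ME$. The set $B=A^2\cap M$ is $K^{O(1)}$-tripling. Put $\eps=K^{-C_2}$, where $C_2$ is an absolute constant, large in terms of $C_1$. Let $\bH$ be the group generated by the sets $X^{-1}X$, as $X$ ranges over \emph{all} varieties carrying an $\eps$-diffuse measure supported on $B^2$. By diffuseness $\bH$ preserves each $V_j$.

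\begin{lemma}\label{lem:soluble}
The group $\bH$ is soluble.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:generate}, the $K^{O(1)}$-tripling set $B^2\cap\bH$ is $K^{O(1)}\eps$-diffuse in $\bH$. Suppose that $\bH$ is insoluble. Then Proposition~\ref{prop:pivot} gives a nontrivial $\eps^{-c}$-quasirandom subgroup $P\subset A^{16}\cap M\cap\bH$. By Lemma~\ref{lem:gowers}(2), $P\subset A^4$. By the same lemma and induction on word length, $P^g\subset A^4$ for all $g\in G$.

As $P$ is perfect, some $y\in P$ fails to centralize some $E_i$. This $E_i$ is not full, since $y\in M$. By Lemma~\ref{lem:field} we have $q_i\gtrsim\eps^{-1/3}$, so $E_i$ is $\eps^{-c}$-quasirandom. The uniform measure $\kappa$ on $y^{G_0}$ is supported on $A^4$, and $\|\kappa\|_{E_i}\lesssim\eps^c$ by Lemma~\ref{lem:lie}(2). Lemmas~\ref{lem:density} and~\ref{lem:gowers}(2) give $E_i\subset A^4$. So $E_i$ is full, a contradiction.
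\end{proof}

By the Lie--Kolchin theorem $\bH$ has an eigenvector $v_j$ in each $V_j$. The spans of the sets $A_kv_j$ increase strictly with $k$ until they reach $V_j$. So $\F^n$ has a basis $g_1v_{j(1)},\dots,g_nv_{j(n)}$ with all $g_i\in A_m$. Let $\bD$ be the group of diagonal matrices in this basis. Then
\begin{equation}\label{eq:diagonal}
x^{g_1},\dots,x^{g_n}\in\bH\quad\Longrightarrow\quad x\in\bD .
\end{equation}

\subsection{Reaching a torus}

We need to know how far $\bH$ is from being normalized by $G$.

\begin{lemma}\label{lem:conjugate}
Let $g\in A_k$, $k\ge1$, and let $B'\subset B^2$. There is $B''\subset B'$ with $|B''|\ge K^{-O(k)}|B'|$ such that, whenever a subset of $B''$ is $\eps$-diffuse in a variety $X$, we have $(X^{-1}X)^g\subset\bH$.
\end{lemma}

\begin{proof}
The set $(B')^g$ lies in $A_{2k+4}\cap M$. By Lemma~\ref{lem:basic}(2) we can choose $B''$ with $(B'')^g\subset zB^2$ for some $z$. Then $z^{-1}X^g$ is one of the varieties in the definition of $\bH$.
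\end{proof}

We apply this for $g_1,\dots,g_n$ in turn. Each time we must pass to a new diffuse subset, at a cost of $1/\eps$ for each dimension lost. The varieties will be nested, so each dimension is paid for only once.

Let $B_0=B\subset B^2$ and $X_0=\prod\GL(V_j)$. Then $\dim X_0\le mn$, and $\deg X_0\le2^{mn}$ by B\'ezout's theorem. Suppose that $B_{i-1}\subset X_{i-1}$ have been chosen. Apply Lemma~\ref{lem:conjugate} to $g_i$ and $B_{i-1}$ to obtain $B''$. Then apply Lemma~\ref{lem:select} to $B''$ and $X_{i-1}$. This gives $X_i\subset X_{i-1}$ and $B_i=B''\cap X_i$ with
\[
(B_i^{-1}B_i)^{g_i}\subset\bH,\qquad \Phi_\eps(B_i,X_i)\ge K^{-O(m)}\Phi_\eps(B_{i-1},X_{i-1}).
\]
Thus $|B_n|\ge\Phi_\eps(B_n,X_n)\ge K^{-O(mn)}|B|$. The sets $B_i$ are nested, so $B_n^{-1}B_n\subset\bD$ by \eqref{eq:diagonal}. We conclude that
\begin{equation}\label{eq:torus}
|B^2\cap\bD|\ge K^{-O(mn)}|B| .
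\end{equation}

\subsection{A normal torus with no small roots}

The torus $\bD$ has dimension only $n$, so inside it we can afford much stronger diffuseness. Put $\eta=\eps K^{-C_3m}$, where $C_3$ is a large absolute constant. We have $\deg\bD\le2^n$. By Lemma~\ref{lem:select} and \eqref{eq:torus} there is a variety $X\subset\bD$ such that $B^*=B^2\cap X$ is $\eta$-diffuse in $X$ and
\[
|B^*|\ge(\eta/2)^n|B^2\cap\bD|\ge K^{-O(mn)}|B| .
\]
For $g\in A_{3m+1}$, the subset of $B^*$ given by Lemma~\ref{lem:conjugate} has density $K^{-O(m)}$. It is therefore still $\eps$-diffuse in $X$, if $C_3$ is large. Hence $(X^{-1}X)^g\subset\bH$ for all $g\in A_{3m+1}$.

For $k\ge0$ let $\bZ_k$ be the closed connected group generated by the sets $(X^{-1}X)^g$ with $g\in A_k$. Let $\bZ=\bigcup_k\bZ_k$. This group is normalized by $G$ and preserves each $V_j$. By \eqref{eq:diagonal}, $\bZ_{2m+1}\le\bD$.

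Fix $j,j'$. The images of $\bZ_0,\dots,\bZ_{2m+1}$ in $\GL(V_j+V_{j'})$ form an increasing chain of tori of dimension at most $2m$, so two consecutive terms agree. Since $\bZ_{k+1}$ is generated by the groups $\bZ_k^a$ with $a\in A_1$, the images are constant from then on. Thus $\bZ$ and $\bZ_{2m}$ have the same image in every $\GL(V_j+V_{j'})$. In particular $\bZ\le\bD$.

Put $T=M\cap\bZ$. This is an abelian normal subgroup of $G$ which commutes with $E$. Fix $x_0\in B^*$. Since $x_0^{-1}B^*\subset A_8\cap T$, we have $[M:T]_A\le K^{O(mn)}$. Now $A^2\cap G_0\subset(A^6\cap M)E$, because $G_0=ME$ and $E\subset A^4$. So Lemma~\ref{lem:basic}(3) gives
\[
[G:TE]_A=[G:G_0]_A\,[G_0:TE]_A\lesssim[M:T]_A\le K^{O(mn)} .
\]

It remains to check (ii). A root $\alpha$ of $T$ is the restriction of a character $x\mapsto x_{ii}(x^{-1})_{i'i'}$ of $\bD$, which is a polynomial of degree $2$. This character factors through some $\GL(V_j+V_{j'})$ and is nontrivial on $\bZ$, so it is nontrivial on $\bZ_{2m}$. Hence it is not constant on $(x_0^{-1}X)^g$ for some $g\in A_{2m}$. It therefore takes at least $1/(2\eta)$ values on $(x_0^{-1}B^*)^g\subset A_{4m+8}\cap T$. By Lemma~\ref{lem:basic}(3),
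\[
[T:\ker\alpha]_A\ge K^{-O(m)}/\eta\ge1/\eps\ge D
\]
if $C_3$ is large. This proves Proposition~\ref{prop:normal}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:finite} we may assume $\F=\bar\F_p$. Recall that $K$ has been replaced by $n^nK$. Replacing it further by a bounded power, we may assume that the set $\bar A$ of Section~\ref{sec:part1} is also $K$-tripling.

Apply Proposition~\ref{prop:normal} to $\bar A$, and let $\Gamma\nsgp G$ be the preimage of $TE$. By Lemma~\ref{lem:basic}(3), $A$ meets $K^{O(mn)}$ cosets of $\Gamma$. The subgroup $H=\gamma_n(\Gamma)$ is normal in $G$, and Proposition~\ref{prop:lift} supplies all the remaining assertions.
\end{proof}

\end{document}
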